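\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\diff}{\mathrm d}
\newcommand{\Rc}{\mathring{R}}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Einstein metrics on Gromov--Thurston manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in all sufficiently large dimensions, every Gromov--Thurston manifold built over a regular cover of Gromov and Thurston's arithmetic orbifold carries an Einstein metric. Nothing is assumed about the injectivity radius, the volume of the branch locus or the degree of branching. The metrics are not locally homogeneous, and they are negatively curved for all degrees up to a bound exponential in the dimension. In the remaining dimensions $n\geq 4$ we obtain Einstein metrics once the injectivity radius exceeds an absolute constant, again with no volume hypothesis (but with a bound on the degree when $n=4$). The proof uses the approximate solution of Fine and Premoselli, with the dimension as the large parameter. It rests on a sup-norm estimate for the linearised Einstein operator whose constant is polynomial in the dimension, logarithmic in the volume of the branch locus and independent of the degree.
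\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Einstein metrics on branched covers}

A metric is \emph{Einstein} when its Ricci tensor is a constant multiple of the metric itself. Apart from the locally symmetric spaces, few closed manifolds are known to carry negatively curved Einstein metrics. This article concerns covers of hyperbolic manifolds branched along totally geodesic submanifolds of codimension two, which were introduced by Gromov and Thurston \cite{GT}. We begin with the existence results available for branched covers.

\begin{enumerate}
\item \textbf{Dimension four.} Fine and Premoselli \cite{FP} consider sequences of hyperbolic 4-manifolds $M_k$ with injectivity radius $i(M_k)\to\infty$. The branch locus is required to have normal injectivity radius at least $\frac12 i(M_k)$ and area $O(e^{5i(M_k)/2})$. For a fixed degree and all large $k$, the cyclic branched cover has a negatively curved Einstein metric.

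\item \textbf{Higher dimensions.} Hamenst\"adt and J\"ackel \cite{HJ} found examples in each dimension $n\geq4$. They use subgroup separability to send the normal injectivity radius to infinity whilst the branch locus stays fixed, which makes the error in the gluing small in $L^2$. J\"ackel \cite{J} proved a general perturbation theorem for errors which are small in $C^0$ and $L^2$.

\item \textbf{K\"ahler analogues.} Guenancia and Hamenst\"adt \cite{GH} found negatively curved K\"ahler--Einstein metrics on branched covers of suitable ball quotients.
\end{enumerate}

These are asymptotic results: the dimension and the degree are fixed, and the collar around the branch locus is made very wide. They leave open the question, raised in \cite{FP} and \cite{HJ}, of whether \emph{all} Gromov--Thurston manifolds admit Einstein metrics. Hamenst\"adt \cite{H} conjectures that this is so for every totally geodesic branch locus in every closed hyperbolic manifold of dimension at least four. We prove it in large dimensions for the manifolds defined next.

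\subsection{Statement of the results}

Let $n\geq4$ and $f=-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. We identify $\H^n$ with the upper sheet of $\{f=-1\}$. The automorphisms of $(\Z[\sqrt2]^{n+1},f)$ which preserve this sheet form a cocompact lattice $\Gamma_0$ of isometries of $\H^n$. For $j=1,2$, let $s_j\in\Gamma_0$ be the reflection which changes the sign of $x_j$.

\begin{definition}\label{def-GT}
Let $\Gamma$ be any torsion-free normal subgroup of finite index in $\Gamma_0$, and put $N=\H^n/\Gamma$. Let $H_j\subset N$ be the union of the codimension-one components of the fixed locus of $s_j$, and put $\Sigma_N=H_1\cap H_2$. A \emph{Gromov--Thurston manifold} with base $N$ and degree $l\geq2$ is a closed manifold $X$ with a finite covering $X\to N$ branched along $\Sigma_N$, whose ramification degree is $l$ at every point above $\Sigma_N$.
\end{definition}

This is the construction described in \cite[\S2.1]{FP}, with an arbitrary normal subgroup in place of a principal congruence subgroup. As explained there, one obtains such an $X$ for every $N$ and $l$ by passing to a finite cover in which the preimage of $\Sigma_N$ bounds, and then taking a cyclic branched cover. (The same name is used for a wider class in \cite{HJ,H}.) Our main result is the following.

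\begin{theorem}\label{main}
There is an integer $n_0$ such that every Gromov--Thurston manifold of dimension $n\geq n_0$ carries an Einstein metric which is not locally homogeneous. This metric has negative sectional curvature whenever the degree $l$ and the base $N$ satisfy
\[
l\leq \max\left\{1.01,\ \cosh\left(\tfrac12 i(N)\right)\right\}^{n/3}.
\]
\end{theorem}

Below $n_0$ we need a large injectivity radius, but still no condition on volume.

\begin{theorem}\label{main-low}
There are absolute constants $i_0,c>0$ with the following property. Let $X$ be a Gromov--Thurston manifold of dimension $n$ and degree $l$ whose base has $i(N)\geq i_0$. If $n\geq5$, the conclusions of Theorem~\ref{main} hold for $X$. If $n=4$ and $l\leq e^{c\,i(N)}$, then $X$ carries a negatively curved Einstein metric which is not locally homogeneous.
\end{theorem}

Both theorems follow from a criterion which involves neither arithmetic nor symmetry. Let $M$ be a closed hyperbolic $n$-manifold, $n\geq4$, and let $\Sigma\subset M$ be a non-empty, closed, embedded, totally geodesic submanifold of codimension two. For $l\geq2$, write $M_l$ for the orbifold with underlying space $M$ and cone angle $2\pi/l$ along $\Sigma$. A metric on $M_l$ pulls back to a smooth metric on any cover with ramification degree $l$ everywhere above $\Sigma$. Put
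\[
\V=\max\left\{3,\ \vol(\Sigma),\ \frac1{i(M)}\right\},
\qquad
\Lambda=\begin{cases} n\log\V & \text{if } n\geq16,\\ \V&\text{if } 5\leq n\leq 15,\\ l\,\V&\text{if } n=4.\end{cases}
\]

\begin{theorem}\label{criterion}
There is an absolute constant $C_0$ with the following property. Suppose that $\Sigma$ has normal injectivity radius at least $R>0$, where
\begin{equation}\label{hyp}
\cosh(R)^n\geq\Lambda^{C_0}.
\end{equation}
Then $M_l$ carries a metric $g$ with $\Ric(g)=-(n-1)g$ which is invariant under every isometry of $(M,\Sigma)$ and is not locally homogeneous. If $l\leq\cosh(R)^{n/3}$, then $g$ has negative sectional curvature.
\end{theorem}

The essential point is that $C_0$ does not depend on $n$. When $\log \V$ is polynomial in $n$, condition \eqref{hyp} allows collars of width $O(\sqrt{n^{-1}\log n})$. For $n\leq 15$ and fixed $l$, Theorem~\ref{criterion} is a version of the $L^2$ argument of \cite{HJ}.

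These results do not settle Hamenst\"adt's conjecture. We do not treat narrow collars in small dimensions, nor arbitrary branch loci which violate \eqref{hyp}, and we say nothing about uniqueness. We also do not know whether the curvature stays negative beyond the stated range of $l$. The constant $n_0$ is effective, but we have not computed it.

\subsection{Brief outline of the proof}

The first step, in \S\ref{arith}, is arithmetic. Integrality bounds the normal injectivity radius of $\Sigma_N$ below, independently of $n$ and $\Gamma$. The volume of $\Sigma_N$ is unbounded, but almost all of it is accounted for by symmetry. We replace $(N,\Sigma_N)$ by a commensurable pair $(M,\Sigma)$ with $\vol(\Sigma)\leq e^{Cn^4}$.

In \S\ref{approx} we recall the approximate solution of \cite{FP}. Its error is of order $\cosh(R)^{1-n}$, which is exponentially small in $n$ even when $R$ is fixed. To use this we must keep every constant in the perturbation argument polynomial in $n$. In particular, the volume can only be allowed to enter through its logarithm.

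In \S\ref{continuity} we set up a continuity method and reduce it to a sup-norm estimate for the linearised operator, using Koiso's $L^2$ inequality \cite{K}. The estimate is proved in \S\ref{key-proof}, where we treat three regions in turn. Far from $\Sigma$ we use the heat semigroup of the hyperbolic metric, which we control by a method due to Bamler \cite{B2}. Nearer to $\Sigma$ we take $L^2$ norms over the normal discs only, and apply the maximum principle along $\Sigma$. Finally, when $l$ is large there is a core in which the circles around $\Sigma$ are very short. There we average over the circles, in the spirit of Bamler's treatment of Dehn filling \cite{B1}.

\section{A quotient with small branch locus}\label{arith}

Throughout the article, $C$ denotes an absolute constant whose value may change from line to line. In this section we fix $\Gamma$ as in Definition~\ref{def-GT}. We write $f(\cdot,\cdot)$ for the bilinear form of $f$, and a superscript $\sigma$ for Galois conjugation. The form $f^\sigma$ is positive definite.

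\subsection{The normal injectivity radius}

A point of $\H^n$ lies over $H_j$ exactly when it is fixed by a reflection $t_j\in s_j\Gamma$. Since $\Gamma$ acts freely, distinct reflections in $s_j\Gamma$ have disjoint mirrors. If $t_1$ and $t_2$ have a common fixed point, their commutator lies in $\Gamma$ and so is trivial. Moreover $t_1\neq t_2$, because $s_1s_2\notin\Gamma$, so the two mirrors are orthogonal. The preimage of $\Sigma_N$ is therefore the union of a family $\mathcal S$ of disjoint copies of $\H^{n-2}$, each of which determines a pair $(t_1,t_2)$.

\begin{lemma}\label{width}
Distinct members of $\mathcal S$ are at distance at least $2R$, where
\[
\cosh R=\max\left\{1.01,\ \cosh\left(\tfrac12 i(N)\right)\right\}.
\]
\end{lemma}

\begin{proof}
Distinct members lie in the mirrors of distinct reflections $t,t'\in s_j\Gamma$, for some $j$. Let $d$ be the distance between these mirrors. Then
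\[
\tau=\tr(tt')-(n-3)=4\cosh^2d
\]
has the form $a+b\sqrt2$ with $a,b\in\Z$. Since $t^\sigma$ and $t'^\sigma$ are distinct Euclidean reflections, $0\leq\tau^\sigma<4\leq\tau$, and so $b\geq1$. If $b=1$ then $a\geq3$, whilst if $b\geq2$ then $\tau\geq4\sqrt2$. In both cases $\tau\geq3+\sqrt2$, which gives $\cosh(d/2)>1.01$. Finally, $tt'\in\Gamma$ has translation length $2d$, so $d\geq i(N)$.
\end{proof}

\subsection{The volume estimate}

Consider the group
\[
G=\{\gamma\in\Gamma_0:\gamma s_j\gamma^{-1}\in s_j\Gamma\text{ for }j=1,2\}.
\]
Because $\Gamma$ is normal, $G$ contains $\Gamma$ and preserves $\mathcal S$. Let $G_1$ consist of the elements of $G$ congruent to the identity modulo $3$. It is normal in $G$, of index at most $9^{(n+1)^2}$. Put $M=\H^n/G_1$ and let $\Sigma\subset M$ be the image of $\bigcup\mathcal S$.

\begin{proposition}\label{volume}
$M$ is a closed manifold with $i(M)\geq1/3$, and $\vol(\Sigma)\leq e^{Cn^4}$.
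\end{proposition}

\begin{proof}
Regard $\mathcal Z=\Z[\sqrt2]^{n+1}$ as a lattice of rank $m=2n+2$. For $y\in\H^n$, define a positive definite form on $\mathcal Z\otimes_\Z\R$ by
\[
q_y(z)=f(z)+2f(z,y)^2+f^\sigma(z^\sigma).
\]
It satisfies $q_{\gamma y}(\gamma z)=q_y(z)$ for $\gamma\in\Gamma_0$. The eigenvalues of $q_{y'}$ relative to $q_y$ are $e^{2d(y,y')}$, $e^{-2d(y,y')}$ and $1$. So the determinant of $q_y$ on $\mathcal Z$ does not depend on $y$, and evaluating on the $x_0$-axis shows that it equals $2\cdot8^{n+1}$.

Suppose that $\gamma=1+3Y\in G_1$ moves $y$ by less than $\log2$. With respect to $q_y$ we have $\|\gamma\|<2$, hence $\|Y\|<1$. Since $Y$ preserves $\mathcal Z$, it is nilpotent. Thus $\gamma^\sigma$ is unipotent and preserves a definite form, so $\gamma=1$. This proves that $M$ is a manifold with $i(M)\geq\frac12\log2>1/3$. It is closed because $G_1$ has finite index in $\Gamma_0$.

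For $0\neq z\in\mathcal Z$, the algebraic integer $f(z)$ is non-zero, so $q_y(z)\geq|f(z)|+f(z)^\sigma\geq2$. Hermite's inequality \cite[\S2.2]{Ma} provides a $\Z$-basis with $\prod q_y(z_i)\leq(4/3)^{m(m-1)/2}\det q_y$. It follows that $q_y(z_i)\leq b$ for each $i$, where $b=e^{Cn^2}$.

For each $y\in S\in\mathcal S$, choose such a basis and let $(t_1,t_2)$ be the reflections attached to $S$. Define the \emph{type} of $y$ to be the triple of matrices
\[
f(z_i,z_k),\qquad f(t_1z_i,z_k),\qquad f(t_2z_i,z_k).
\]
The $t_j$ preserve $q_y$, so all entries and their conjugates are bounded by $b$. There are therefore at most $(2b+1)^{6m^2}\leq e^{Cn^4}$ types.

Let $y\in S$ and $y'\in S'$ have the same type, and let $\gamma$ be the additive automorphism of $\mathcal Z$ taking one basis to the other. It preserves the non-degenerate form $f(\cdot,\cdot)$, and so is $\Z[\sqrt2]$-linear. It also satisfies $\gamma t_j\gamma^{-1}=t_j'$. After changing its sign if necessary, $\gamma\in G$ and $\gamma S=S'$. In the basis chosen for $y'$, the Gram matrices $Q,Q'$ of $q_{\gamma y}$ and $q_{y'}$ have entries bounded by $b$ and determinant at least $1$. Cramer's rule gives
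\[
e^{2d(\gamma y,y')}\leq\tr(Q^{-1}Q')\leq m^2(m-1)!\,b^m ,
\]
so $d(\gamma y,y')\leq Cn^3$. Hence $\bigcup\mathcal S$ is covered, modulo $G$, by $e^{Cn^4}$ balls of dimension $n-2$ and radius $Cn^3$. Each has volume at most $e^{Cn^4}$. Multiplying by $[G:G_1]$ gives the result.
\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{main-low}, assuming Theorem~\ref{criterion}}

Take $(M,\Sigma)$ as above and $R$ as in Lemma~\ref{width}. Then $\Sigma$ is embedded, its normal injectivity radius is at least $R$, and $\log\V\leq Cn^4$. Moreover $\log\cosh R\geq(1+i(N))/C$.

If $n\geq16$ then $\Lambda\leq Cn^5$, so \eqref{hyp} holds as soon as either $n$ or $i(N)$ exceeds an absolute constant. If $5\leq n\leq15$ then $\Lambda\leq C$, and \eqref{hyp} holds for large $i(N)$. If $n=4$ then $\Lambda\leq Cl$. In this case both \eqref{hyp} and $l\leq\cosh(R)^{4/3}$ hold when $i(N)$ is large and $l\leq e^{c\,i(N)}$ with $c$ small.

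Theorem~\ref{criterion} now gives an Einstein metric on $M_l$ which is invariant under $G/G_1$. Its lift to $\H^n$ is a $G$-invariant orbifold metric with cone angle $2\pi/l$ along $\bigcup\mathcal S$. Since $\Gamma\subset G$, it descends to $N$, and its pull-back to $X$ is the required metric. \qed

\section{The approximate solution}\label{approx}

From now on $M,\Sigma,l,R$ are as in Theorem~\ref{criterion}. We write $g_0$ and $g_\Sigma$ for the hyperbolic metrics of $M$ and $\Sigma$, and put
\[
U=\cosh R,\qquad\epsilon=U^{(1-n)/2}.
\]
The notation $x\lesssim y$ means that $x\leq\Lambda^Cy$, where the absolute constant $C$ does not depend on $C_0$. This absorbs absolute constants and fixed powers of $n$. Tensors are measured in the Hilbert--Schmidt norm, so a contraction of tensors of bounded order satisfies $|S*T|\lesssim|S||T|$. We will impose finitely many lower bounds on $C_0$. Since $\epsilon\leq\Lambda^{-3C_0/8}$, any given quantity $\lesssim\epsilon$ may be assumed small.

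Our conventions are $\Delta=-\nabla^*\nabla$ and $(\Rc h)_{ab}=R_{apbq}h^{pq}$, with the sign for which $\Rc g=\Ric$.

\subsection{The model Einstein metric}

The tube of radius $R$ around $\Sigma$ is a flat disc bundle. On it we consider metrics
\begin{equation}\label{ansatz}
\frac{\diff u^2}{V(u)}+V(u)\,\diff\theta^2+u^2g_\Sigma,\qquad\theta\in\R/2\pi\Z.
\end{equation}
The choice $V=u^2-1$ gives $g_0$, with $u=\cosh d(\cdot,\Sigma)$. Put $v=\sqrt{(n-3)/(n-1)}$. We recall the following from \cite[Proposition 3.2 and Lemma 3.3]{FP}. The function
\begin{equation}\label{model}
V=u^2-1+au^{3-n}
\end{equation}
gives a metric with $\Ric=-(n-1)g$. There is a unique $a\in(0,\frac2{n-1}v^{n-3})$ for which the largest root $u_a\in(v,1)$ of $V$ satisfies $V'(u_a)=2/l$. For this $a$, the metric on $\{u\geq u_a\}$ is a smooth orbifold metric with cone angle $2\pi/l$ along the axis $\{u=u_a\}$. We fix this $a$.

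For any $V$, the fibres $D$ of the tube are totally geodesic, with area form $\diff A=\diff u\,\diff\theta$. The volume form is $u^{n-2}\diff A\,\mathrm{dvol}_\Sigma$. The curvature operator is diagonal in an adapted frame. Planes tangent to $D$, mixed planes and planes tangent to $\Sigma$ have curvatures $-\kappa_D$, $-\kappa$ and $-\kappa_\Sigma$ respectively, where
\[
\kappa_D=\frac{V''}2,\qquad\kappa=\frac{V'}{2u},\qquad\kappa_\Sigma=\frac{1+V}{u^2}.
\]

\begin{lemma}\label{model-facts}
The model \eqref{model} has the following properties.
\begin{enumerate}
\item $1/6\leq v^{n-1}\leq1/2$ and $V\leq u^2$.
\item $1/l\leq\kappa\leq1$, whilst $\kappa_D=n-1-(n-2)\kappa$ and $(n-3)\kappa_\Sigma=n-1-2\kappa$. In particular $\kappa_D,\kappa_\Sigma\geq1$.
\item $V'$ is increasing and $(V')^2\geq4V\kappa_D$.
\item The region $\mathcal T=\{V'\leq1/2\}$ lies in $\{u<1\}$, and $\kappa\geq1/4$ outside $\mathcal T$.
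\end{enumerate}
\end{lemma}

\begin{proof}
The sequence $v^{n-1}$ increases from $3^{-3/2}$ to $e^{-1}$, and $au^{3-n}\leq2/(n-1)$. This gives part~1. The function $\kappa=1-\frac{n-3}2au^{1-n}$ increases from $1/(lu_a)$ towards $1$, and the identities in part~2 are Einstein's equations. For part~3, note that $V''>0$ and $((V')^2-2VV'')'=-2VV'''\geq0$. Finally, $\kappa(1)\geq1-v^{n-1}\geq1/2$, so $V'\geq1$ for $u\geq1$, whilst $\kappa\geq V'/2$ for $u\leq1$. This gives part~4.
\end{proof}

Write $g_D$ for the metric of the fibre. Symmetric 2-tensors on the tube split orthogonally as
\[
\E_0\oplus\E_1\oplus\E_2\oplus\E_T .
\]
Here $\E_0$ is spanned by $g_D$ and $g_\Sigma$, and $\E_1$ consists of the mixed tensors. The bundles $\E_2$ and $\E_T$ consist of the trace-free tensors on $D$ and on $\Sigma$ respectively. The splitting is parallel along $D$ and is preserved by $\Rc$. For the model, the eigenvalues of $\Rc$ are
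\begin{equation}\label{eigenvalues}
-(n-1)\text{ and }n\kappa-(n-1)\text{ on }\E_0,\qquad\kappa\text{ on }\E_1,\qquad\kappa_D\text{ on }\E_2,\qquad\kappa_\Sigma\text{ on }\E_T.
\end{equation}
In particular $\Rc\leq\kappa_\Sigma\leq\frac{n-1}{n-3}$ on the complement of $\E_2$.

Let $\rho$ be the distance to the axis, so that $\diff u/\diff\rho=\sqrt V$. In the polar frame $(e_\rho,e_\theta)$ of $D$, the components of a section of $\E_j$, for $j=1,2$, can be written as complex-valued functions on which
\begin{equation}\label{spin}
\nabla_{\partial_\theta}=\partial_\theta+\tfrac{j}{2}\sqrt{-1}\,V' .
\end{equation}

Finally, let $\pi$ be the orthogonal projection onto $TD$ and put $\alpha=\diff\log u$. If $Y$ is a vector field on $D$ and $Z$ is tangent to $\Sigma$, then $\nabla_ZY=\alpha(Y)Z$. So $\nabla\pi$ is linear in $\alpha$ and polynomial in $\pi$. Moreover
\begin{equation}\label{alpha}
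|\alpha|^2=\frac V{u^2},\qquad\nabla\alpha=\kappa\,g_D+Vg_\Sigma-\alpha\otimes\alpha .
\end{equation}

\subsection{The interpolated metric}

Fix a smooth function $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[3/4,\infty)$. Let $\bar g$ be the metric on $M_l$ which equals $g_0$ outside the tube, and inside it is given by \eqref{ansatz} with
\[
V=u^2-1+au^{3-n}\chi\big((u/U)^n\big),\qquad u_a\leq u<U.
\]
This is the metric of \cite{FP}, except that the gluing takes place in a thinner band. It agrees with the model on $\{u^n\leq U^n/2\}$, and it is invariant under the isometries of $(M,\Sigma)$. We identify $M_l$ with $M$ on $\{u^n\geq2\}$ using the coordinates above. Conditions which bound $u$ below are understood to hold outside the tube. Norms and derivatives on $M_l$ refer to $\bar g$. Put $E=\Ric(\bar g)+(n-1)\bar g$.

\begin{proposition}\label{approx-prop}
The metric $\bar g$ has the following properties.
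\begin{enumerate}
\item $\|\Rm\|_{C^2}\lesssim1$. For any $u_0>0$, the function $\chi((u/u_0)^n)$ has $C^2$ norm $\lesssim1$ on the tube.
\item $\|E\|_{C^2}\lesssim\epsilon^2$ and $\|E\|_{L^2}\lesssim\epsilon\,\V^{1/2}$.
\item On $\{u^n\geq U^n/2\}$, the curvature tensor differs from that of constant curvature $-1$ by $\lesssim\epsilon^2$. Everywhere, $\sec(\bar g)\leq-1/l$.
\item On $\{u^n\geq2\}$ we have $g_0/4\leq\bar g\leq4g_0$. In the part of this region inside the tube, $\bar g-g_0$ and its first two derivatives with respect to $g_0$ are $\lesssim u^{1-n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The curvature tensor is built from $\bar g$, $\pi$ and the functions $\kappa_D,\kappa,\kappa_\Sigma$. These functions, and $V/u^2$, have their first few derivatives in $\log u$ bounded by $n^C$, since $u^{1-n}\leq6$. The same is true of the cut-off functions. Part~1 now follows from \eqref{alpha}.

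In the band $U^n/2\leq u^n\leq U^n$, the three curvature functions differ from $1$ by $\lesssim U^{1-n}=\epsilon^2$, and the same bound holds for their derivatives. The tensor $E$ is supported in this band, whose volume is at most $2\pi U^{n-1}\vol(\Sigma)$. Together with Lemma~\ref{model-facts}, this gives parts~2 and~3.

When $u^n\geq2$ we have $u^2-1\geq1/n$. So the function
\[
\frac V{u^2-1}=1+a\chi u^{1-n}\frac{u^2}{u^2-1}
\]
lies in $[1,4]$, and differs from $1$ by $\lesssim u^{1-n}$, together with its derivatives. The polar frame of $g_0$ has derivatives $\lesssim1$ in this region. This proves part~4.
\end{proof}

\section{The continuity method}\label{continuity}

\subsection{The gauge condition}

We use DeTurck's gauge. For a metric $g$ on $M_l$, let $W^k=g^{ij}(\Gamma^k_{ij}(g)-\Gamma^k_{ij}(\bar g))$ and
\[
\Phi(g)=2\Ric(g)+2(n-1)g-\mathcal L_Wg .
\]
If $\Phi(g)=0$, the contracted Bianchi identity gives $\nabla^*_g\nabla_g W=\Ric(g)W$. When $\Ric(g)<0$, integration by parts forces $W=0$, and so $g$ is Einstein.

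Put $L=\nabla^*\nabla-2\Rc$. Writing $g=\bar g+h$ and expanding the formula of Shi \cite[Lemma 2.1]{S}, we have
\begin{multline}\label{expansion}
\Phi(g)=2E+Lh+E*h+(\bar g^{ab}-g^{ab})\nabla_a\nabla_bh\\
+g^{-1}*g^{-1}*\nabla h*\nabla h+g^{-1}*\Rm*h*h .
\end{multline}
Each $*$-expression is a sum of contractions whose number and coefficients do not depend on $n$.

\subsection{The linearisation is coercive}

We will use the Weitzenb\"ock inequality on which Koiso's theorem rests (\cite{K}, see also \cite[Chapter 12]{Be}). For any compactly supported symmetric 2-tensor on a Riemannian orbifold,
\begin{equation}\label{weitz}
\int|\nabla h|^2\geq\int\langle\Rc h-\Ric\circ h,h\rangle .
\end{equation}
On $\E_2$ the resulting bound for $L$ degenerates as $l\to\infty$. We repair this using the angular derivative. We also need a version of the estimate on a single fibre.

\begin{proposition}\label{coercive}
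The following inequalities hold.
\begin{enumerate}
\item For every symmetric 2-tensor $h$ on $M_l$,
\[
\|h\|_{L^2}^2+\|\nabla h\|_{L^2}^2\lesssim\int_{M_l}\langle Lh,h\rangle .
\]
\item Let $n\geq16$ and let $h$ be supported in $\{u^n\leq U^n/2\}$. Write $\nabla^D$ for the derivative along a fibre $D$. Then
\[
\int_D|h|^2u^{n-2}\diff A\lesssim\int_D\left(|\nabla^Dh|^2-2\langle\Rc h,h\rangle\right)u^{n-2}\diff A .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In either part, let $\mathcal Q$ denote the right-hand side. Let $h_2$ be the $\E_2$-component of $h$. Using the measure appropriate to each part, put
\[
I=\int_{\mathcal T}|h_2|^2,\qquad J=\int|h|^2-I .
\]
We claim that for $n\geq5$ in part~1, and for $n\geq16$ in part~2,
\begin{equation}\label{two-bounds}
\mathcal Q\geq2I-2nJ\qquad\text{and}\qquad\mathcal Q\geq\frac n{16}J .
\end{equation}
These inequalities give $J\leq4\mathcal Q$ and $2I\leq33\mathcal Q$. Since $\Rc\leq n$, the bound on $\nabla h$ in part~1 follows as well.

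For the first inequality, expand $h_2$ in a Fourier series on a circle in $\mathcal T$. There $0\leq V'\leq1/2$, so $|k+V'|\geq V'$ for every integer $k$. By \eqref{spin} and Lemma~\ref{model-facts},
\[
\int|\nabla_{e_\theta}h_2|^2\diff\theta\geq\frac{(V')^2}V\int|h_2|^2\diff\theta\geq4\kappa_D\int|h_2|^2\diff\theta .
\]
Since $\Rc=\kappa_D\geq1$ on $\E_2$, this component contributes at least $2I$ over $\mathcal T$. Everything else contributes at least $-2nJ$.

Now consider the second inequality in part~1. By \eqref{weitz},
\[
\mathcal Q\geq\int\langle(n-1)h-\Rc h-E\circ h,h\rangle .
\]
In the model region, $n-1-\Rc$ equals $(n-2)\kappa$ on $\E_2$. This is positive, and is at least $(n-2)/4$ outside $\mathcal T$. On the other summands $n-1-\Rc\geq n-3$, because $\kappa_\Sigma\leq2$ when $n\geq5$. Outside the model region the integrand is at least $(n-3)|h|^2$, by Proposition~\ref{approx-prop}. This proves the claim for part~1.

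When $n=4$, all the eigenvalues \eqref{eigenvalues} are at most $3-2\kappa$. The same inequality then gives $\mathcal Q\geq\frac2l\|h\|_{L^2}^2$, which is enough since $l\leq\Lambda$.

It remains to prove the second inequality in part~2. The form $\mathcal Q$ splits over the summands. Put $\beta=(n-2)/2$ and $\eta=u^\beta h_2$. Integration by parts on $D$ gives
\[
\int_D|\nabla^Dh_2|^2u^{n-2}\diff A=\int_D\left(|\nabla^D\eta|^2+\Big(2\beta\kappa+\beta(\beta-1)\frac V{u^2}\Big)|\eta|^2\right)\diff A .
\]
By \eqref{weitz} on the surface $D$, we have $\int|\nabla^D\eta|^2\diff A\geq2\int\kappa_D|\eta|^2\diff A$. So $h_2$ contributes at least $\int(n-2)\kappa|h_2|^2u^{n-2}\diff A$ to $\mathcal Q$, as before.

For $h'=h-h_2$ we use a Hardy inequality. The measure is $u^{n-2}\sqrt V\,\diff\rho\,\diff\theta$. Its density vanishes at $\rho=0$ and has logarithmic derivative
\[
H=\frac{V'}{2\sqrt V}+(n-2)\frac{\sqrt V}u .
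\]
By Lemma~\ref{model-facts}, $H^2\geq\kappa_D+2(n-2)\kappa\geq n-1$. From $\int H|h'|^2=-\int\partial_\rho|h'|^2$ and Cauchy--Schwarz, we get $\int|\nabla^Dh'|^2\geq\frac{n-1}4\int|h'|^2$. This suffices, because $\frac{n-1}4-2\frac{n-1}{n-3}\geq\frac n{16}$ for $n\geq16$.
\end{proof}

\subsection{The proof assuming a key estimate}

We will solve
\begin{equation}\label{path}
\Phi(\bar g+h)=2(1-t)E,\qquad t\in[0,1],
\end{equation}
starting from $h=0$ at $t=0$. To avoid Schauder constants, we estimate derivatives by Bernstein's method.

\begin{lemma}\label{apriori}
There is an absolute constant $C_1$ such that if $h$ is a smooth solution of \eqref{path} with $\|h\|_{C^2}\leq\Lambda^{-C_1}$, then:
\begin{enumerate}
\item the derivative of $\Phi$ at $\bar g+h$ is an isomorphism $C^{2,1/2}\to C^{0,1/2}$;
\item $\|Lh\|_{C^0}\lesssim\epsilon+\|h\|_{C^2}^2$ and $\|h\|_{L^2}\lesssim\epsilon\,\V^{1/2}$;
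\item $\|h\|_{C^2}\lesssim\|h\|_{C^0}+\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{expansion} and one integration by parts,
\[
\Big|\int\langle\diff\Phi(s)-Ls,s\rangle\Big|\lesssim(\epsilon+\|h\|_{C^2})\big(\|s\|^2_{L^2}+\|\nabla s\|^2_{L^2}\big).
\]
So $\diff\Phi$ is injective, by Proposition~\ref{coercive}. It is elliptic with scalar symbol, hence of index zero, which proves part~1.

Equations \eqref{expansion} and \eqref{path} give
\[
|Lh|\lesssim|E|+|h||\nabla^2h|+|\nabla h|^2+|h|^2 .
\]
This implies the first bound in part~2. It also gives
\[
|\langle Lh,h\rangle|\lesssim|E||h|+\|h\|_{C^2}(|h|^2+|\nabla h|^2).
\]
Integrating and absorbing the last term by Proposition~\ref{coercive}, we get $\|h\|_{L^2}\lesssim\|E\|_{L^2}$.

For part~3, put $\Box=g^{ab}\nabla_a\nabla_b$. Differentiate \eqref{path} up to twice and commute derivatives. Since $\|\Rm\|_{C^2}\lesssim1$ and $\|h\|_{C^2}\leq1/2$, we find that $|\Box\nabla^jh|\lesssim\epsilon+\sum_{i\leq j+1}|\nabla^ih|$ for $j=0,1,2$. So there is $P\geq1$ with $P\lesssim1$ such that
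\[
\Box|\nabla^jh|^2\geq\tfrac12|\nabla^{j+1}h|^2-P\Big(\epsilon^2+\sum_{i\leq j}|\nabla^ih|^2\Big).
\]
Let $p=8P$ and $F=|\nabla^2h|^2+p|\nabla h|^2+p^2|h|^2$. Then
\[
\Box F\geq|\nabla^2h|^2+p|\nabla h|^2-3Pp^2(\epsilon^2+|h|^2).
\]
At a maximum of $F$, this gives $F\lesssim\epsilon^2+|h|^2$.
\end{proof}

The remaining ingredient is the following linear estimate, which is proved in \S\ref{key-proof}.

\begin{theorem}\label{key}
Let $0<\delta\leq\Lambda^{-4}$ and suppose that $U^n\geq2\delta^{-10}$. Then every smooth symmetric 2-tensor $h$ on $M_l$ satisfies
\[
\|h\|_{C^0}\lesssim\delta\|h\|_{C^2}+\delta^{-8}\left(\|Lh\|_{C^0}+\V^{-1/2}\|h\|_{L^2}\right).
\]
The implied constant does not depend on $\delta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{criterion}, assuming Theorem~\ref{key}]
Combine Lemma~\ref{apriori} with Theorem~\ref{key}. We obtain $P=\Lambda^C$, with $C\geq\max\{4,C_1\}$, such that any solution of \eqref{path} with $\|h\|_{C^2}\leq1/P$ satisfies
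\[
\|h\|_{C^2}\leq P\delta\|h\|_{C^2}+P\delta^{-8}\left(\epsilon+\|h\|_{C^2}^2\right)
\]
for every admissible $\delta$. Take $\delta=1/(4P)$. Choose $C_0$ so large that $\epsilon\leq\delta^{18}$, which also ensures $U^n\geq2\delta^{-10}$. If $\|h\|_{C^2}\leq\delta^9$, then both terms involving $h$ on the right can be absorbed, and
\begin{equation}\label{improve}
\|h\|_{C^2}\leq\tfrac12\delta^{-9}\epsilon\leq\tfrac12\delta^9 .
\end{equation}

Consider the set of $t\in[0,1]$ for which \eqref{path} has a smooth solution with $\|h\|_{C^2}\leq\delta^9$ that is invariant under the isometries of $(M,\Sigma)$. This set contains $0$. It is open by \eqref{improve}, Lemma~\ref{apriori} and the inverse function theorem on invariant tensors. It is closed because Schauder estimates on the fixed orbifold $M_l$ turn a $C^2$ bound into bounds on all derivatives. So it contains $1$, and we obtain $g=\bar g+h$ with $\Phi(g)=0$ and $\|h\|_{C^2}\lesssim\epsilon$.

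The curvatures of $g$ and $\bar g$ differ by $\lesssim\epsilon$. Hence $\Ric(g)<0$, and $g$ is Einstein. If $l\leq U^{n/3}$, then $l\epsilon\leq U^{-n/24}\leq\Lambda^{-C_0/24}$. Since $\sec(\bar g)\leq-1/l$, it follows that $\sec(g)<0$ when $C_0$ is large.

Finally, on the axis we have $lu_a\geq2/\sqrt3$, and so
\[
\kappa_D-1=(n-2)\Big(1-\frac1{lu_a}\Big)>\frac14 .
\]
Thus $g$ has a sectional curvature below $-9/8$ on the axis. Where $\bar g$ is hyperbolic, all sectional curvatures of $g$ are above $-9/8$. So $g$ is not locally homogeneous.
\end{proof}

\section{Proving the key estimate}\label{key-proof}

Fix $h\neq0$ and $\delta$ as in Theorem~\ref{key}, and note that $\delta\leq1/(2n)$. We write
\[
A=\|h\|_{C^2},\qquad B=\|Lh\|_{C^0}+\V^{-1/2}\|h\|_{L^2}.
\]
Define $u_*$ by $u_*^n=\delta^{-10}$, and put $\xi=\chi((u/u_*)^n)$. The function $\xi$ is supported in the model region. We divide $M_l$ into three parts.
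\begin{enumerate}
\item The \emph{far region} $\mathcal F=\{u^n\geq u_*^n/4\}$, which includes the complement of the tube.
\item The \emph{intermediate region}, where $u^n\leq u_*^n/4$ and $V'\geq\delta$.
\item The \emph{core} $\mathcal C=\{V'<\delta\}$. This is empty unless $l>2/\delta$. In particular it is empty when $n=4$.
\end{enumerate}
The facts we need about heat semigroups are collected in Proposition~\ref{heat}.

\subsection{The far region}

\begin{proposition}\label{far}
If $n\geq16$, then $\sup_{\mathcal F}|h|\lesssim B+u_*^{4-n}A$.
\end{proposition}

\begin{proof}
Put $\tilde h=(1-\chi(u^n/4))h$. This vanishes for $u^n\leq2$ and equals $h$ for $u^n\geq4$, so we may regard it as a tensor on $(M,g_0)$. In this proof we work with $g_0$, and write $L_0$ for the corresponding operator. By Proposition~\ref{approx-prop},
\[
|L_0\tilde h|\lesssim B+u^{3-n}A
\]
in the tube, whilst $|L_0\tilde h|\leq B$ outside it. Put $w=\xi u^{3-n}$, extended by zero. Since $u^{3-n}\leq w+2u_*^{3-n}$, we can write $L_0\tilde h=f_1+f_2$, where the $f_j$ are continuous and
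\[
|f_1|\lesssim Aw,\qquad|f_2|\lesssim B+u_*^{3-n}A .
\]
Part~3 of Proposition~\ref{heat} gives $|e^{-tL_0}f_2|\lesssim B+u_*^{3-n}A$ for all $t\geq0$.

To treat $f_1$, note that $\Delta u^{3-n}=-2(n-3)u^{3-n}$. Hence $\Delta w+2(n-3)w\lesssim u_*^{3-n}$, and the maximum principle gives $e^{t\Delta}w\lesssim e^{-2(n-3)t}w+u_*^{3-n}$. By part~1 of Proposition~\ref{heat},
\[
|e^{-tL_0}f_1|\lesssim A\left(e^{-2(n-4)t}w+e^{2t}u_*^{3-n}\right).
\]
Let $t_0=\frac12\log u_*$. For $t\leq t_0$, the right-hand side is $\lesssim u_*^{4-n}A$ on $\mathcal F$. For $t=t_0$ it is $\lesssim u_*^{4-n}A$ on all of $M$, because $w\leq1$. By part~3 of Proposition~\ref{heat}, this second bound persists for all $t\geq t_0$.

Finally, by part~2 of Proposition~\ref{heat}, there is $T\leq C\Lambda^2$ with $|e^{-TL_0}\tilde h|\lesssim\V^{-1/2}\|h\|_{L^2}$. The result now follows from the identity
\[
\tilde h=e^{-TL_0}\tilde h+\int_0^Te^{-tL_0}(f_1+f_2)\,\diff t .\qedhere
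\]
\end{proof}

\subsection{The intermediate region}

\begin{lemma}\label{area}
Let $y$ be a point of the intermediate region, lying in the fibre $D$. There is a set $\Omega\subset D\cap\{\xi=1\}$, of area at least $\delta^3/2$, whose points are within distance $2\delta$ of $y$.
\end{lemma}

\begin{proof}
Move radially outwards from $y$ by a distance in $[\delta/2,\delta]$. Since $|\diff\log u|\leq1$ and $\delta\leq1/(2n)$, this at most doubles $u^n$, so we remain in $\{\xi=1\}$. Since $\partial_\rho\sqrt V=V'/2\geq\delta/2$, each circle we reach has length at least $\delta^2$. Let $\Omega$ consist of an arc of length $\delta^2$ in each of these circles, centred on the ray through $y$.
\end{proof}

\begin{proposition}\label{middle}
Outside the core, $|h|\lesssim\delta A+\delta^{-8}B$.
\end{proposition}

\begin{proof}
Suppose first that $n\geq16$. On $\mathcal F$ the claim follows from Proposition~\ref{far}. For $x\in\Sigma$, write $D_x$ for the fibre over $x$ and put
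\[
F(x)=\int_{D_x}|\xi h|^2u^{n-4}\diff A .
\]
The Laplacian on functions is $\Delta=\Delta'+u^{-2}\Delta_\Sigma$, where $\Delta'$ is the Laplacian of the fibre with respect to the measure $u^{n-2}\diff A$. Therefore
\[
\Delta_\Sigma F(x)=\int_{D_x}\Delta|\xi h|^2\,u^{n-2}\diff A .
\]
Let $x$ be a maximum of $F$. Then this integral is non-positive. With all integrals taken over $D_x$ against $u^{n-2}\diff A$, it follows that
\[
\int\left(|\nabla(\xi h)|^2-2\langle\Rc(\xi h),\xi h\rangle\right)\leq\int\langle L(\xi h),\xi h\rangle=\int\left(\xi^2\langle Lh,h\rangle+|\diff\xi|^2|h|^2\right).
\]
The integration by parts in the last step takes place within the fibre, because $\xi$ depends only on $u$. The support of $\xi$ in $D_x$ has measure at most $2\pi u_*^{n-1}$, and $\diff\xi$ is supported in $\mathcal F$. So part~2 of Proposition~\ref{coercive} and Cauchy--Schwarz give
\[
\Big(\int|\xi h|^2\Big)^{1/2}\lesssim u_*^{(n-1)/2}\Big(B+\sup_{\mathcal F}|h|\Big)\lesssim u_*^{(n-1)/2}B+u_*^{(7-n)/2}A\lesssim\delta^{-5}B+\delta^{5/2}A .
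\]
Here we used Proposition~\ref{far} and the inequality $(n-7)/2\geq n/4$.

Now $u^{-2}\leq3$ and $u^{n-4}\geq1/6$, and $x$ maximises $F$. So the same bound holds for the norm of $\xi h$ in $L^2(\diff A)$ on \emph{every} fibre. The function $|h|$ is $A$-Lipschitz. Averaging over the set $\Omega$ of Lemma~\ref{area}, we find that at any point of the intermediate region,
\[
|h|\lesssim\delta A+\delta^{-3/2}\left(\delta^{-5}B+\delta^{5/2}A\right)\lesssim\delta A+\delta^{-8}B .
\]

Suppose now that $n\leq15$. Then $\delta\leq i(M)$ and $\|h\|_{L^2}\lesssim B$. Every point $y$ outside the core is within distance $C\delta$ of all points of some set of volume at least $\delta^{n+1}/C$. Indeed, if $u(y)\leq2$, take the product of $\Omega$ with a ball of radius $\delta$ in $\Sigma$. Otherwise take the $g_0$-ball of radius $\delta$ about $y$, and use part~4 of Proposition~\ref{approx-prop}. Averaging over this set gives $|h(y)|\lesssim\delta A+\delta^{-(n+1)/2}B$, as required.
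\end{proof}

\subsection{The core}

Theorem~\ref{key} follows from Proposition~\ref{middle} and the next result.

\begin{proposition}\label{core}
Suppose that $\mathcal C$ is non-empty, so that $n\geq5$. Then
\[
\sup_{\mathcal C}|h|\lesssim\sup_{\partial\mathcal C}|h|+\delta A+B .
\]
\end{proposition}

\begin{proof}
On $\mathcal C$, Lemma~\ref{model-facts} gives $\sqrt V\leq\delta$, $\kappa\leq\delta$ and $u\leq1$. Let $\hat h$ be the average of $h$ under the rotations in $\theta$. The Killing field $\partial_\theta$ has length $\sqrt V$, and its covariant derivative is $V'/2$ times the rotation of $TD$. Hence $|h-\hat h|\lesssim\delta A$ on $\mathcal C$. Averaging commutes with $L$, so $|L\hat h|\leq B$. It also does not increase the $C^2$ norm on $\mathcal C$ or the supremum on $\partial\mathcal C$.

Write $\hat h=h_0+h_1+h_2+h_T$ according to the splitting of \S\ref{approx}. By \eqref{alpha}, the first two derivatives of the four projections are $\lesssim\delta$ on $\mathcal C$. So there is $b\lesssim\delta A+B$ such that each component $h_\bullet$ satisfies $|Lh_\bullet|\leq b$ on $\mathcal C$.

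For $j=0,1,2$, at an interior maximum of $|h_j|$ we have
\[
|\nabla h_j|^2-2\langle\Rc h_j,h_j\rangle\leq b|h_j| .
\]
We claim that the left-hand side is at least $|h_j|^2$. For $j=0$, this holds because $\Rc\leq n\kappa-(n-1)\leq-1$ on $\E_0$. For $j=1,2$, rotational invariance forces $h_j$ to vanish on the axis. Away from the axis, \eqref{spin} and Lemma~\ref{model-facts} give
\[
|\nabla_{e_\theta}h_j|^2=\frac{j^2(V')^2}{4V}|h_j|^2\geq j^2\kappa_D|h_j|^2 .
\]
The claim follows from $\kappa_D-2\kappa=n-1-n\kappa\geq1$ when $j=1$, and from $4\kappa_D-2\kappa_D\geq1$ when $j=2$. Thus $|h_j|\leq\sup_{\partial\mathcal C}|h|+b$ for $j=0,1,2$.

It remains to treat $h_T$. Write $h_T=u^2s$, where $s$ is a family of trace-free tensors on $\Sigma$ depending on $u$. Then $|h_T|=|s|_{g_\Sigma}$ and
\[
|\nabla h_T|^2-2\langle\Rc h_T,h_T\rangle=|\partial_\rho s|^2+\frac{|\nabla^\Sigma s|^2}{u^2}+\frac{2V}{u^2}|s|^2-\frac{2(1+V)}{u^2}|s|^2 .
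\]
This identity holds for every invariant section of $\E_T$. By polarisation, the $\E_T$-component of $Lh_T$ corresponds to $-\Delta's+u^{-2}L_\Sigma s$, where $L_\Sigma=\nabla^*\nabla-2$ on $(\Sigma,g_\Sigma)$. So
\begin{equation}\label{s-eq}
|-\Delta's+u^{-2}L_\Sigma s|\leq b\quad\text{on }\mathcal C .
\end{equation}

We next claim that there is $\mu>0$, with $1/\mu\lesssim1$, such that
\begin{equation}\label{decay}
\|e^{-tL_\Sigma}\|_{C^0\to C^0}\lesssim e^{-2\mu t}.
\end{equation}
We apply Proposition~\ref{heat} to $\Sigma$, which has dimension $n-2\geq3$, volume at most $\V$ and injectivity radius at least $1/\V$. If $n\leq15$, parts~1 and~2 give \eqref{decay} with $\mu=1/2$. If $n\geq16$, the operator norm is at most $6n$ for all $t$, by part~3. By part~2 it is at most $1/2$ at some time $T\leq C\Lambda^2$. The semigroup property then gives \eqref{decay}.

Put $S(t)=e^{\mu t}e^{-tL_\Sigma}s$, the semigroup being applied for each fixed $u$. By \eqref{decay}, $S(t)\to0$ as $t\to\infty$, so $|S|$ attains its maximum on $[0,\infty)\times\overline{\mathcal C}$. If it does so over $\partial\mathcal C$, then $|S|\lesssim\sup_{\partial\mathcal C}|h|$. Otherwise, at the maximum we have $\partial_t|S|^2\leq0$ and $\Delta'|S|^2\leq0$. These give
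\[
\langle L_\Sigma S,S\rangle\geq\mu|S|^2,\qquad\langle-\Delta'S,S\rangle\geq0 .
\]
The semigroup commutes with the operator in \eqref{s-eq}, and $u\leq1$. So \eqref{s-eq} and \eqref{decay} yield $\mu|S|^2\lesssim b|S|$ at the maximum. In both cases $|s|=|S(0)|\lesssim\sup_{\partial\mathcal C}|h|+b$.
\end{proof}

This proves Theorem~\ref{key}, and with it Theorems~\ref{main}, \ref{main-low} and~\ref{criterion}.

\appendix
\section{Technical results on heat kernels}

Part~3 below uses rotational symmetry to reduce the heat kernel of a vector bundle to a scalar inequality. This idea is due to Bamler \cite{B2}, who obtains $L^1$ estimates on all symmetric spaces of non-compact type. We give a proof because we need the dependence on the dimension.

\begin{proposition}\label{heat}
Let $Y$ be a closed hyperbolic manifold of dimension $m\geq3$ and injectivity radius at least $\iota$, where $0<\iota\leq1$. Let $L=\nabla^*\nabla-2\Rc$, and let $s$ be a continuous symmetric 2-tensor.
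\begin{enumerate}
\item $|e^{-tL}s|\leq e^{2t}e^{t\Delta}|s|$ for $t\geq0$.
\item $\|e^{-tL}s\|_{C^0}\leq e^{Cm^2}\iota^{-m/2}e^{-(m-2)(t-1)}\|s\|_{L^2}$ for $t\geq1$.
\item If $m\geq5$, then $\|e^{-tL}s\|_{C^0}\leq6m\|s\|_{C^0}$ for $t\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The operator $\Rc$ equals $1$ on trace-free tensors and $-(m-1)$ on multiples of the metric. So part~1 follows from Kato's inequality and the maximum principle.

For part~2, let $p_t$ be the scalar heat kernel. The Harnack inequality of Li and Yau \cite{LY}, with $\Ric=-(m-1)$, gives
\[
p_1(x,z)\leq2^me^{1/2+2m^2}p_2(y,z)\qquad\text{when }d(x,y)\leq1.
\]
Integrate over $y\in B(x,\iota)$, a ball of volume at least $(\iota/m)^m$. This gives $p_1\leq e^{Cm^2}\iota^{-m}$. By part~1 and Cauchy--Schwarz, $e^{-L}$ maps $L^2$ to $C^0$ with norm at most $e^{Cm^2}\iota^{-m/2}$. Finally, $L\geq m-2$ on $L^2$, by \eqref{weitz}.

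For part~3, note that the semigroup is a contraction on multiples of the metric. On trace-free tensors, let $K_t(y)$ be the heat kernel of $L$ on $\H^m$, centred at a point $o$. It suffices to show that $\int|K_t|\leq5m$.

Let $r=d(o,y)>0$, and identify the fibres at $o$ and $y$ by parallel transport. Let $e_1,\dots,e_{m-1}$ be an orthonormal basis of $\partial_r^\perp$. Write $\Omega_i$ for the action on trace-free tensors of the infinitesimal rotation in the plane $(\partial_r,e_i)$. Under $\mathrm O(m-1)$, the trace-free tensors split into three inequivalent, absolutely irreducible summands. The equivariant map $K=K_t(y)$ is a scalar on each of them. The operator $-\sum\Omega_i^2$ is the difference of the Casimir operators of $\mathrm{SO}(m)$ and $\mathrm{SO}(m-1)$, and acts on the summands by $2$, $m+2$ and $2m$. Hence
\[
\sum_i|\Omega_iK|^2=\sum_i|K\Omega_i|^2\geq2|K|^2 .
\]

The Killing field generating the corresponding rotation about $o$ has value $\sinh r\,e_i$ at $y$. Its covariant derivative acts as $\cosh r\,\Omega_i$ at $y$ and as $\Omega_i$ at $o$. Since the heat kernel is invariant,
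\[
\sinh r\,\nabla_{e_i}K=\cosh r\,\Omega_iK-K\Omega_i .
\]
The triangle inequality now gives $\sum_i|\nabla_{e_i}K|^2\geq2\tanh^2(r/2)|K|^2$. The function $|K|$ is radial, so Kato's inequality uses only $\nabla_{\partial_r}K$. From $\partial_tK=\Delta K+2K$ we conclude that, in the weak sense,
\[
(\partial_t-\Delta)|K|\leq\left(2-2\tanh^2(r/2)\right)|K|=\frac4{1+\cosh r}|K| .
\]

Put $\Theta=1+8/(1+\cosh r)$, so that $1\leq\Theta\leq5$. For $m\geq5$, direct calculation gives
\[
\Delta\Theta+\frac{4\Theta}{1+\cosh r}=\frac{20-(8m-20)\cosh r}{(1+\cosh r)^2}\leq0 .
\]
By Kato's inequality, $|K_t|$ is at most $me^{2t}$ times the scalar heat kernel of $\H^m$. This justifies integration by parts, so $\int\Theta|K_t|$ is non-increasing in $t$. It also shows that the limit of this integral as $t\to0$ is at most $5m$, which completes the proof.
\end{proof}

\end{document}
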